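# Sampling Smooth Discrete Distributions with Subpolynomially Many Gradient Evaluations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient-based samplers for discrete distributions aim to update many coordinates for the price of one gradient. We show that for a broad class of potentials this gain is nearly the full dimension $d$. The main tool is an extension of the Gaussian integral trick from quadratic potentials to polynomials of any fixed degree. It leads to an exactly reversible Markov chain. For potentials with mean-field smoothness of order $k$, one step costs $O(\log d)$ derivative queries and gives the contraction guarantee of order $d^{1-2/k}$ single-site Gibbs updates, at any temperature. Under spectral independence, a sample with total variation error $\varepsilon$ then needs $O(d^{a}\log(1/\varepsilon))$ function and gradient evaluations, for every $a>0$. This covers high-temperature mixed $p$-spin models. For binary variables we also locate a sharp threshold. The query complexity is subpolynomial when the discrete Hessian has spectral width below one, and exponential when the width may exceed one.

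## 1 Introduction

Let $\mathcal A\subset[-1,1]$ be a finite set with at least two points. We wish to sample from
$$\pi(s)\propto \exp(f(s)),\qquad s\in\mathcal S=\mathcal A^d,$$
where $f$ is differentiable on $[-1,1]^d$. Even for independent coordinates, a single-site sampler needs order $d$ updates. One gradient carries information about all $d$ coordinates, and automatic differentiation delivers it at roughly the cost of one function value. This observation underlies the samplers of Grathwohl et al. (2021), Zhang et al. (2022), Rhodes and Gutmann (2022), and the Discrete-HAMS (DHAMS) sampler of Zhou and Tan (2025a).

The basic question for these methods is how much of the factor $d$ a gradient can remove. DHAMS is rejection-free for linear potentials, and its preconditioned version is rejection-free for quadratic ones (Zhou and Tan, 2025b). Beyond degree two, the unmodelled part of the potential limits the number of coordinates that can move together. For dense non-quadratic targets such as $p$-spin models, all total variation guarantees known to us use at least a fixed power of $d$ evaluations. For continuous well-conditioned log-concave targets, by contrast, $d^{o(1)}$ queries were recently shown to suffice (OpenAI, 2026a).

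In this work, we obtain a subpolynomial bound for discrete targets. We construct Gaussian auxiliary variables, each depending nonlinearly on the state, that lower the degree of the potential one step at a time. Given a bounded number of them, the coordinates of a large block are independent up to a negligible error. We call the resulting sampler High-order Auxiliary Variable Gradient (HAVG). There are three main results.

- HAVG is faster than the Gibbs sampler by a factor close to $d$ on every mean-field potential, in both $\chi^2$ and relative entropy (Theorem 1).
- Under spectral independence, $O(d^a\log(1/\varepsilon))$ evaluations suffice for every $a>0$, without a warm start (Theorem 2).
- For binary variables, the complexity jumps from subpolynomial to exponential at spectral width one (Theorem 3).

Gradient-free algorithms on $\mathcal S$ need order $d/\log d$ evaluations even for linear potentials (Proposition 4). All proofs are in the Supplement.

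**Notation.** We write $|\cdot|$ for the Euclidean norm. For a multilinear form, $\|\cdot\|$ is its supremum over unit vectors. The Gaussian density is $\mathcal N(\cdot|\mu,V)$. The distribution on $\mathcal A$ proportional to $e^{g}$ is $\mathrm{Softmax}(g)$. The letter $C$ denotes constants that may change between lines and never depend on $d$.

## 2 Related Methods

### 2.1 Gibbs sampling

Let $C_P$ and $C_E$ be the smallest constants such that, for all positive $g$,
$$\mathrm{Var}_\pi(g)\le C_P\sum_i \mathrm E_\pi \mathrm{Var}(g|s_{-i}),\qquad \mathrm{Ent}_\pi(g)\le C_E\sum_i \mathrm E_\pi \mathrm{Ent}(g|s_{-i}). \tag{1}$$
Both are at least one. The random-scan Gibbs sampler has relaxation time $C_Pd$, and each update contracts relative entropy by the factor $1-1/(C_Ed)$.

We call $\pi$ *$\zeta$-spectrally independent*, with $\zeta\ge1$, if every reweighted measure $\mu(s)\propto\pi(s)\exp(\sum_i u_i(s_i))$ satisfies
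$$\mathrm{Var}_\mu\Big(\sum_i\varphi_i(s_i)\Big)\le\zeta\sum_i\mathrm{Var}_\mu(\varphi_i(s_i))\quad\text{for all functions }\varphi_i. \tag{2}$$
This holds if $C_P\le\zeta$ for all such $\mu$ (Anari et al., 2024).

Lee (2023) showed that resampling a random block speeds up the Gibbs sampler in proportion to the block size. Using product proposals, he obtained $\tilde O(\sqrt d)$ parallel time for high-temperature $p$-spin models. Anari, Das and Haqi (2026) keep the quadratic part of the block potential and treat higher terms as a remainder, so the number of blocks per sweep is still a power of $d$. Parallel algorithms such as these and that of Liu and Yin (2022) count rounds, and a round may contain many evaluations. We count every evaluation.

### 2.2 First-order samplers

The Norm Constrained Gradient and Auxiliary Variable Gradient (AVG) samplers, as well as DHAMS, build product proposals from a linearization of $f$. Gissler et al. (2026) prove contraction for related samplers under Dobrushin-type conditions, with pairwise interactions of order $1/d$. Barboni et al. (2026) derive scaling limits for discrete Hamiltonian dynamics.

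### 2.3 Gaussian integral trick

Suppose that $f(s)=s^{\mathrm T}Qs/2$ and $A^{\mathrm T}A=Q+\lambda I$. Given $y\sim\mathcal N(As,I)$, the coordinates of $s$ are independent (Hubbard, 1959; Martens and Sutskever, 2010). This identity drives the preconditioned samplers of Rhodes and Gutmann (2022) and Zhou and Tan (2025b). Bauerschmidt and Bodineau (2019) used it to write high-temperature Ising measures as log-concave mixtures of product measures. Mikulincer and Piana (2024) study non-Gaussian localization schemes for tensor Ising models, with the aim of proving spectral gaps.

## 3 Gaussian Integral Trick for Polynomials

### 3.1 Lowering the degree

For a polynomial $g$ on $\mathbb R^n$, define
$$U(x)=\int_0^1\{\nabla g(ux)-\nabla g(0)\}\,du .$$
Then $x^{\mathrm T}U(x)$ is the sum of all terms of $g$ of degree at least two. Draw $y\sim\mathcal N(cx+U(x)/c,I)$ for some $c>0$. Expanding the square gives
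$$\log\frac{\mathcal N(y|cx+U/c,I)}{\mathcal N(y|0,I)}=c\,y^{\mathrm T}x-\frac{c^2}{2}|x|^2-x^{\mathrm T}U+\frac{y^{\mathrm T}U}{c}-\frac{|U|^2}{2c^2}. \tag{3}$$
The first two terms are separable in $x$, and the third cancels the nonlinear part of $g$. The fourth has degree one less than $g$. The fifth may have higher degree, but it is quadratic in the size of $g$. Repetition therefore removes all terms of first order in $g$, then all terms of second order, and so on, much as in a normal form computation.

### 3.2 Iteration

Let $P$ be a polynomial with no constant or linear terms. Put $g_0=P$. For $t=0,\dots,T-1$, let $U_t$ be the field above for $x\mapsto g_t(x)$, and set
$$y_{t+1}\sim\mathcal N\big(cx+U_t(x)/c,\ I\big),\qquad g_{t+1}=g_t-x^{\mathrm T}U_t+\frac{y_{t+1}^{\mathrm T}U_t}{c}-\frac{|U_t|^2}{2c^2}. \tag{4}$$
Write $y=(y_1,\dots,y_T)$, and let $p(y|x)$ be its density. Define
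$$\omega(y)=c\sum_t y_t+\nabla_xg_T(0),\qquad [g]=n^{-1}\sup_{|w|\le\sqrt n}|g(w)| .$$

**Proposition 1.** *For $D\ge2$, $\alpha\in(0,1]$ and $r\ge1$, there are constants $T$, $\gamma>0$ and $C$ with the following property. Suppose that $n\ge C$, $\deg P\le D$, $[P]\le n^{-\alpha}$ and $c=n^{-\gamma}$. Then*
$$e^{P(x)}p(y|x)=\mathcal N(y|0,I)\exp\Big\{\omega(y)^{\mathrm T}x-\frac{Tc^2}{2}|x|^2+h(x,y)\Big\}. \tag{5}$$
*For $|x|\le\sqrt n$ and $y\in\Omega=\{y:|y|\le3\sqrt{Tn}\}$,*
$$|h(x,y)|\le Cn^{-r},\qquad \|\nabla\omega(y)\|+\|\nabla_y^2\{\omega(y)^{\mathrm T}x\}\|\le Cc,\qquad p(\Omega^c|x)\le Te^{-n/2}. \tag{6}$$
*Drawing $y$, evaluating $p(y|x)$ and evaluating $\omega(y)$ each take at most $C$ evaluations of $\nabla P$.*

Thus a small polynomial interaction of any degree, after adding a separable quadratic, is a positive mixture of external fields. The relative error is an arbitrary negative power of $n$, uniformly on the cube.

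## 4 High-order Auxiliary Variable Gradient (HAVG)

### 4.1 Smoothness and queries

Let $L\ge1$ and $1\le\varrho\le\sqrt d$. We call $f$ *$(k,L,\varrho)$-smooth* if it is $C^k$ and
$$\|\nabla^jf(x)\|\le L\varrho^{2-j},\qquad 2\le j\le k,\quad x\in[-1,1]^d. \tag{7}$$
The linear part of $f$ is unrestricted, and no convexity is assumed. We call $f$ *mean-field* with constants $(L_k)$ if it is $(k,L_k,\sqrt d)$-smooth for every $k$. Examples include:

- quadratic potentials of bounded operator norm, sparse or dense;
- polynomials of fixed degree whose nonlinear part is $O(d)$ on the ball $|x|\le\sqrt d$;
- functions $d\,G(x/\sqrt d)$, where $G$ has bounded derivatives of all orders.

Regression potentials $\sum_i\ell_i(w_i^{\mathrm T}s)$ satisfy (7) if the $\ell_i$ have bounded derivatives, $\|\sum_iw_iw_i^{\mathrm T}\|\le1$ and $|w_i|\le1/\varrho$.

A *query* returns a value of $f$, or a vector $\nabla^jf(z)[x,\dots,x,\cdot]$ with $1\le j<k$, at a point of the cube. For a polynomial of degree $q$, interpolation gives such a vector exactly from $q$ gradients. In general, $k$ gradients give it to any precision. Theorem 2 and its consequences count only plain evaluations of $f$ and $\nabla f$. Arithmetic is exact throughout.

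### 4.2 Block and quadratic step

Fix $k\ge3$. Take $T$ and $\gamma$ from Proposition 1 with $D=k$, $\alpha=1/(2k)$ and $r=1$. Set
$$m=\lceil1/\gamma\rceil,\qquad \kappa=(32mL)^{-2/k},\qquad n=\lfloor\kappa\varrho^{2-4/k}\rfloor,\qquad c=n^{-\gamma}.$$
Choose a uniform subset $B$ of $n$ coordinates. Let $F(x)$ be $f$ as a function of $x=s_B$, with the other coordinates held fixed. Taylor expansion at $x=0$ gives
$$F(x)=F(0)+b^{\mathrm T}x+\tfrac12x^{\mathrm T}Qx+P(x)+R(x),$$
where $P$ collects the terms of degrees $3,\dots,k-1$. None of $b,Q,P$ depends on the current value of $s_B$.

Since $\|Q\|\le L$, we can truncate the binomial series for $\sqrt{2L}\,(I+Q/(2L))^{1/2}$ after $O(\log n)$ terms. This gives a symmetric matrix $A$ with
$$\|A^2-Q-2LI\|\le n^{-2},\qquad \|A\|^2\le4L.$$
Draw $y_0\sim\mathcal N(Ax,I)$. The conditional distribution of the block becomes
$$\rho(x)\propto e^{F(x)}\mathcal N(y_0|Ax,I),\qquad x\in\mathcal A^n .$$

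### 4.3 Polynomial step

Draw $y$ by (4), and propose
$$x^*\sim q(\cdot|y)=\prod_{i=1}^n\mathrm{Softmax}\Big([b+Ay_0+\omega(y)]_i\,x_i-\big(L+\tfrac12Tc^2\big)x_i^2\Big). \tag{8}$$
Accept $x^*$ with probability
$$\min\Big\{1,\ \frac{\rho(x^*)\,p(y|x^*)\,q(x|y)}{\rho(x)\,p(y|x)\,q(x^*|y)}\Big\}. \tag{9}$$
Let $K$ be the resulting kernel on $\mathcal A^n$. It is a Metropolis-within-Gibbs kernel, so it is reversible with respect to $\rho$.

**Proposition 2.** *If $f$ is $(k,L,\varrho)$-smooth and $\varrho\ge C(k,L)$, then for all $B$, $s_{B^c}$ and $y_0$,*
$$K^{2m}(x,x')\ge\rho(x')/2\qquad\text{for all }x,x'\in\mathcal A^n .$$

> **Algorithm 1: HAVG.** With current state $s$:
> - Choose $B$, and put $x=s_B$.
> - Draw $y_0\sim\mathcal N(Ax,I)$.
> - Repeat $2m$ times: draw $y$ by (4), propose $x^*$ by (8), and replace $x$ by $x^*$ with probability (9).
> - Set $s_B=x$.

## 5 Query Complexity

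### 5.1 Comparison with Gibbs sampling

**Theorem 1.** *For $k\ge3$ and $L\ge1$, there is $C=C(k,L)$ such that the following holds for every $(k,L,\varrho)$-smooth $f$ with $\varrho\ge C$. The kernel $\mathbf K$ of Algorithm 1 is reversible with respect to $\pi$, and one step uses at most $C\log\varrho$ queries. For every distribution $\nu$,*
$$\chi^2(\nu\mathbf K\|\pi)\le\Big(1-\frac{\varrho^{2-4/k}}{C\,C_P\,d}\Big)\chi^2(\nu\|\pi),\qquad \mathrm{KL}(\nu\mathbf K\|\pi)\le\Big(1-\frac{\varrho^{2-4/k}}{C\,C_E\,d}\Big)\mathrm{KL}(\nu\|\pi).$$

There is no high-temperature assumption. For a mean-field potential and any $a>0$, the relaxation time of HAVG is $O(d^aC_P)$ queries, against $dC_P$ updates for the Gibbs sampler.

### 5.2 Sampling with subpolynomially many evaluations

**Theorem 2.** *Let $a>0$, $\zeta\ge1$ and $k=\max\{3,\lceil8\zeta/a\rceil\}$. Suppose that $f$ is $(k,L,\sqrt d)$-smooth, and that either $\pi$ is $\zeta$-spectrally independent or $C_E\le\zeta$. For every $\varepsilon\in(0,1/2]$, one can draw a sample within total variation distance $\varepsilon$ of $\pi$ using at most*
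$$C(a,\zeta,L,|\mathcal A|)\;d^{a}\log(1/\varepsilon)$$
*evaluations of $f$ and $\nabla f$.*

As an application, take $\mathcal A=\{-1,1\}$ and the mixed $p$-spin potential
$$f(s)=\theta^{\mathrm T}s+\sum_{p=2}^q\frac{\beta_p}{d^{(p-1)/2}}\sum_{i_1,\dots,i_p\ \mathrm{distinct}}G_{i_1\cdots i_p}s_{i_1}\cdots s_{i_p},$$
with independent standard Gaussian coefficients and arbitrary $\theta$. Anari et al. (2024) prove that there is an absolute constant $\beta_*>0$ with the following property. If $\sum_p\beta_p\sqrt{p^3\log p}\le\beta_*$, then with probability $1-e^{-\Omega(d)}$, $C_E$ is bounded independently of $d$.

**Corollary 1.** *Under this condition, for fixed $q$ and $\beta_2,\dots,\beta_q\ge0$, with probability $1-e^{-\Omega(d)}$ the model can be sampled to error $\varepsilon$ with $O(d^a\log(1/\varepsilon))$ evaluations, for every $a>0$.*

### 5.3 A sharp threshold for binary variables

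Let $\mathcal A=\{-1,1\}$, and write $\partial_ig=\{g|_{s_i=1}-g|_{s_i=-1}\}/2$. The discrete Hessian $H(s)=(\partial_i\partial_jf(s))_{ij}$ has zero diagonal. The *spectral width* of $f$ is
$$\max_{s\in\mathcal S}\{\lambda_{\max}(H(s))-\lambda_{\min}(H(s))\}.$$

**Proposition 3.** *If $f$ has spectral width at most $w<1$, then $C_P\le1/(1-w)$.*

For quadratic $f$ this is the theorem of Eldan et al. (2022); Guo et al. (2026) give a different, one-sided criterion in that case. For general $f$, Anari et al. (2024) require the Hessian norm to be below a small absolute constant. Our proof follows the two-spin strategy that Wang (2026) used for Ising models, with an error term small enough to reach $w=1$.

**Theorem 3.** *Let $\mathcal A=\{-1,1\}$.*

*(i) Let $w<1$. For every $a>0$, every mean-field potential with constants $(L_k)$ and spectral width at most $w$ can be sampled to error $\varepsilon\in(0,1/2]$ with $C(a,w,(L_k))\,d^a\log(1/\varepsilon)$ evaluations.*

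*(ii) Let $w>1$. There are constants $(L_k)$ and $c_0>0$ such that, for large $d$, every algorithm that samples all such potentials to error $1/2$ needs at least $e^{c_0d}$ queries in the worst case.*

Part (ii) is an unconditional query counterpart of the computational evidence given by Kunisky (2024) for Ising models. The last result shows that the gain is due to gradients, and that a Lipschitz gradient evaluated at the states is not enough.

**Proposition 4.** *Let $\mathcal A=\{-1,1\}$ and $v\in\{-1,1\}^d$. Sampling all targets $\pi_v(s)\propto\exp(v^{\mathrm T}s)$ to error $1/2$ takes $\Omega(d/\log d)$ evaluations of $f$ at points of $\mathcal S$. For an extension with $\|\nabla^2f\|\le3$ on the cube, the same bound holds even if $\nabla f$ is available at these points.*

## 6 Conclusion

On mean-field potentials, gradient information removes all but a subpolynomial part of the dimension dependence of Gibbs sampling. The mechanism extends the rejection-free constructions for linear and quadratic potentials to any fixed degree, up to a negligible error. It needs no momentum, and our results make no claim about DHAMS itself.

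The results have three limitations. The constants grow very quickly with $k$, and we have not tested the sampler numerically. We count evaluations, so there is no saving in arithmetic when a whole Gibbs sweep already costs about one gradient. Finally, condition (7) with large $\varrho$ excludes strong sparse interactions of order three or more. It remains open whether a bounded discrete Hessian, together with rapid mixing, suffices for $d^{o(1)}$ queries.

## References

Anari, N., Das, A. and Haqi, A. (2026). Parallel sampling from the Ising $p$-spin model. arXiv:2607.12348.

Anari, N., Jain, V., Koehler, F., Pham, H. T. and Vuong, T.-D. (2022). Entropic independence: optimal mixing of down-up random walks. *STOC*.

Anari, N., Jain, V., Koehler, F., Pham, H. T. and Vuong, T.-D. (2024). Universality of spectral independence with applications to fast mixing in spin glasses. *SODA*; arXiv:2307.10466.

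Barboni, R., Grazzi, S. and Zanella, G. (2026). Hamiltonian dynamics for sampling on discrete spaces. arXiv:2608.17961.

Bauerschmidt, R. and Bodineau, T. (2019). A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.* 276.

Cordero-Erausquin, D. (2002). Some applications of mass transport to Gaussian-type inequalities. *Arch. Ration. Mech. Anal.* 161.

Eldan, R., Koehler, F. and Zeitouni, O. (2022). A spectral condition for spectral gap: fast mixing in high-temperature Ising models. *Probab. Theory Related Fields* 182.

Gissler, A., Saremi, S. and Bach, F. (2026). Adjusted scores for discrete Langevin algorithms. arXiv:2602.15587.

Grathwohl, W., Swersky, K., Hashemi, M., Duvenaud, D. and Maddison, C. (2021). Oops I took a gradient: scalable sampling for discrete distributions. *ICML*.

Guo, H., Spielman, D. A. and Zhang, X. (2026). Subgaussian vector balancing by an Ising model. arXiv:2610.18639.

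Hubbard, J. (1959). Calculation of partition functions. *Phys. Rev. Lett.* 3.

Kunisky, D. (2024). Optimality of Glauber dynamics for general-purpose Ising model sampling and free energy approximation. *SODA*.

Lee, H. (2023). Parallelising Glauber dynamics. arXiv:2307.07131.

Liu, H. and Yin, Y. (2022). Simple parallel algorithms for single-site dynamics. *STOC*.

Martens, J. and Sutskever, I. (2010). Parallelizable sampling of Markov random fields. *AISTATS*.

Mikulincer, D. and Piana, A. (2024). Stochastic localization with non-Gaussian tilts and applications to tensor Ising models. Preprint.

OpenAI (2026a). Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math.

Otto, F. and Villani, C. (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173.

Rhodes, B. and Gutmann, M. (2022). Enhanced gradient-based MCMC in discrete spaces. *TMLR*.

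Wang, S. (2026). Optimal mixing of Glauber dynamics for the Sherrington–Kirkpatrick model at $\beta<1/2$. arXiv:2608.22159.

Zhang, R., Liu, X. and Liu, Q. (2022). A Langevin-like sampler for discrete distributions. *ICML*.

Zhou, Y. and Tan, Z. (2025a). Discrete Hamiltonian-assisted Metropolis sampling. arXiv:2507.09807.

Zhou, Y. and Tan, Z. (2025b). Preconditioned Discrete-HAMS: a second-order irreversible discrete sampler. arXiv:2507.21982.

---

# Supplementary Material

## A Proof of Proposition 1

### A.1 Polynomial norms

Let $g$ be a polynomial of degree at most $D'$ on any Euclidean space. For $\lambda\ge1$ and $j\ge0$,
$$\sup_{|w|\le\lambda\sqrt n}\|\nabla^jg(w)\|\le C(D',\lambda)\,n^{1-j/2}\,[g]. \tag{10}$$
To see this, rescale to $n=1$ and assume $j\le D'$. Restrict $g$ to the span of $w$ and the $j$ test directions. This space has dimension at most $D'+1$, and all norms on its polynomials of degree at most $D'$ are equivalent.

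We regard each $g_t$ as a polynomial in the joint variable $w=(x,y_1,\dots,y_T)$, and apply $[\cdot]$ in that variable. Let $\Pi$ retain the terms of degree at least two in $x$. By interpolation, $\Pi g$ is a fixed linear combination of finitely many polynomials $g(ux,y)$ with $u\in[0,1]$. Hence $[\Pi g]\le C[g]$.

Define the linear operator $\mathcal Uh=\int_0^1\nabla_xh(ux,y)\,du$. By (10), $|\mathcal Uh|\le C\sqrt n\,[h]$ on $|w|\le\lambda\sqrt n$. Therefore
$$[y_t^{\mathrm T}\mathcal Uh]\le C[h],\qquad [(\mathcal Uh)^{\mathrm T}\mathcal Uh']\le C[h][h']. \tag{11}$$
All degrees below are at most $2^TD$, so these constants depend only on $T$ and $D$.

### A.2 The identity

Put $h_t=\Pi g_t$. Then $U_t=\mathcal Uh_t$ and $x^{\mathrm T}U_t=h_t$. Since $U_t$ vanishes at $x=0$, (4) gives
$$h_{t+1}=\frac{\Pi(y_{t+1}^{\mathrm T}\mathcal Uh_t)}{c}-\frac{|\mathcal Uh_t|^2}{2c^2},\qquad g_T-h_T=\sum_{t<T}\frac{(I-\Pi)(y_{t+1}^{\mathrm T}\mathcal Uh_t)}{c}. \tag{12}$$
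The last sum is linear in $x$, so it equals $x^{\mathrm T}\nabla_xg_T(0)$. Summing (3) over $t$ proves (5), with $h=h_T$.

### A.3 The remainder

Choose
$$M=\lceil2(r+1)/\alpha\rceil,\qquad T=M^2D,\qquad \gamma=\alpha/(4T),\qquad \eta=n^{-\alpha}.$$
Then $\eta/c^T=\eta^{3/4}\le c$.

Replace $P$ by $\sigma P$, and let $h_{t,\ell}$ be the coefficient of $\sigma^\ell$ in $h_t$. Thus $h_{0,1}=P$, only $1\le\ell\le2^t$ occur, and
$$h_{t+1,\ell}=\frac{\Pi(y_{t+1}^{\mathrm T}\mathcal Uh_{t,\ell})}{c}-\frac1{2c^2}\sum_{i+j=\ell}(\mathcal Uh_{t,i})^{\mathrm T}\mathcal Uh_{t,j}. \tag{13}$$
Induction on $t$, using (11), shows that
$$\deg h_{t,\ell}\le\ell(D-2)+2,\qquad [h_{t,\ell}]\le C(\eta/c^t)^\ell. \tag{14}$$
For the second bound, note that $c^{-1}\le c^{-\ell}$, and that the sum in (13) is present only when $\ell\ge2$.

Suppose that all orders below $\ell$ vanish at some step. By (13) they remain zero, and the sum in (13) is then absent at order $\ell$. Each further step lowers the $x$-degree of $h_{t,\ell}$ by one. After $\ell(D-2)+1$ further steps, $h_{t,\ell}=0$. Since $\sum_{\ell\le M}\{\ell(D-2)+1\}\le T$, all orders up to $M$ vanish at step $T$. Hence
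$$[h_T]\le C\eta^{3(M+1)/4}\le Cn^{-r-1},$$
and (10) gives the first bound in (6).

By (14), $[h_t]/c\le C\eta^{3/4}$ for $t<T$. So (11) and (12) give $[\omega(y)^{\mathrm T}x]\le Cc$. By (10), the joint Hessian of $\omega(y)^{\mathrm T}x$ has norm at most $Cc$ on the region in (6). Its blocks give the second bound.

Let $\xi_t$ be the Gaussian noise in $y_t$. With probability at least $1-Te^{-n/2}$, all $|\xi_t|\le2\sqrt n$. On this event, induction gives
$$|y_{t+1}|\le(c+C\eta^{3/4}+2)\sqrt n\le3\sqrt n$$
for large $n$. This is the third bound.

### A.4 Cost

Exact quadrature computes $U_t(x)$ from a bounded number of values of $\nabla_xg_t$. The field $U_t$ is a gradient in $x$, so its Jacobian is symmetric. Consequently
$$\nabla_xg_{t+1}(x)=\nabla_xg_t(0)+\frac{d}{du}\Big|_{u=0}U_t\Big(x+u\Big\{\frac{y_{t+1}}c-\frac{U_t(x)}{c^2}\Big\}\Big).$$
The derivative is that of a polynomial in $u$ of bounded degree, so interpolation computes it exactly. Induction over the $T$ steps bounds the number of evaluations of $\nabla P$ by a constant. ∎

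## B Proof of Proposition 2

By (7) and the choice of $n$,
$$[P]\le L\sqrt n/\varrho\le Ln^{-1/k},\qquad |R(x)|\le L\varrho^{2-k}n^{k/2}\le L\kappa^{k/2}=\frac1{32m}\quad\text{on }[-1,1]^n.$$
So Proposition 1 applies when $\varrho$ is large. Let $\lambda$ be the product distribution obtained by deleting $\omega(y)$ from (8). By (5),
$$\rho(x)p(y|x)\propto\lambda(x)\,\mathcal N(y|0,I)\exp\{\omega(y)^{\mathrm T}x+h(x,y)+\tilde R(x)\}, \tag{15}$$
where $\tilde R=R+x^{\mathrm T}(Q+2LI-A^2)x/2$. In particular, $|\tilde R|\le1/(32m)+1/n$.

**A comparison chain.** Consider the joint distribution
$$\bar p(x,y)\propto\lambda(x)\,\mathcal N(y|0,I)\,e^{\omega(y)^{\mathrm T}x}\,\mathbf 1\{y\in\Omega\}.$$
Let $\bar K$ be its two-block Gibbs kernel on $x$, and let $\bar\rho$ and $\bar\mu$ be its $x$- and $y$-marginals. Its conditional distribution of $x$ given $y$ is $q(\cdot|y)$.

By (5) and (6), $\bar p(\cdot|x)$ and $p(\cdot|x)$ differ by at most $C/n$ in total variation. By (15), the ratio in (9) is the exponential of the increment of $h+\tilde R$. For $y\in\Omega$, the rejection probability is therefore at most $1/(16m)+C/n$. Thus, for every $x$,
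$$\mathrm{TV}\{K(x,\cdot),\bar K(x,\cdot)\}\le\frac1{16m}+\frac Cn. \tag{16}$$

**Mixing of the comparison chain.** Put $\Lambda(u)=\log\mathrm E_\lambda e^{u^{\mathrm T}x}$. Since $\lambda$ is a product measure on $[-1,1]^n$, we have $|\nabla\Lambda|\le\sqrt n$ and $0\preceq\nabla^2\Lambda\preceq I$.

On the convex set $\Omega$, the density of $\bar\mu$ is proportional to $\exp\{-|y|^2/2+\Lambda(\omega(y))\}$. By the chain rule and (6), the Hessian of $\Lambda\circ\omega$ has norm at most $Cc\le1/2$. So $\bar\mu$ is $\tfrac12$-strongly log-concave.

A $\delta$-strongly log-concave measure satisfies Talagrand's inequality $W_2^2\le(2/\delta)\mathrm{KL}$ (Otto and Villani, 2000; Cordero-Erausquin, 2002). Hence, for every law $\mu$ on $\Omega$,
$$W_2^2(\mu,\bar\mu)\le4\,\mathrm{KL}(\mu\|\bar\mu).$$
For $y,y'\in\Omega$, we also have
$$\mathrm{KL}\{q(\cdot|y)\|q(\cdot|y')\}\le\tfrac12|\omega(y)-\omega(y')|^2\le Cc^2|y-y'|^2.$$
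Take an optimal coupling of $\mu$ and $\bar\mu$. Joint convexity of relative entropy gives
$$\mathrm{KL}(\mu q\|\bar\rho)\le Cc^2W_2^2(\mu,\bar\mu).$$
By data processing, the law $\mu'$ of the next auxiliary variable then satisfies $W_2^2(\mu',\bar\mu)\le4Cc^2W_2^2(\mu,\bar\mu)$. Initially $W_2^2\le36Tn$. Since $c^{2m}\le n^{-2}$,
$$\mathrm{KL}\{\bar K^m(x,\cdot)\|\bar\rho\}\le C/n\qquad\text{for every }x.$$

**Minorization.** Pinsker's inequality and (16) now give $\mathrm{TV}\{K^m(x,\cdot),K^m(x',\cdot)\}\le1/4$ for large $n$. By reversibility and Cauchy–Schwarz,
$$\frac{K^{2m}(x,x')}{\rho(x')}=\sum_z\frac{K^m(x,z)K^m(x',z)}{\rho(z)}\ge\Big\{\sum_z\sqrt{K^m(x,z)K^m(x',z)}\Big\}^2\ge\Big(\frac34\Big)^2>\frac12. \qquad∎$$

## C Proofs of Theorems 1 and 2

### C.1 Erasing coordinates

Let the divergence be $\chi^2$ or $\mathrm{KL}$. Let $\Delta_j$ be the divergence between the marginals of $\nu$ and $\pi$ outside a set $V$, averaged over all $V$ of size $j$. Part (a) below is a version of the result of Lee (2023). Part (b) is the entropic independence argument of Anari et al. (2022). We include both proofs.

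**Lemma 1.** *(a) Let $C_*=C_P$ for $\chi^2$ and $C_*=C_E$ for $\mathrm{KL}$. Then $\Delta_j\le\{1-1/(C_*d)\}^j\Delta_0$.*

*(b) If $\pi$ is $\zeta$-spectrally independent, then for $\mathrm{KL}$ and $j\ge2\zeta$, $\Delta_j\le\{1-(j/d)^{2\zeta}\}\Delta_0$.*

*Proof.* (a) Put $g_V=\mathrm E_\pi(\nu/\pi\,|\,s_{V^c})$, and let $\Phi(t)=t^2$ or $t\log t$. Apply (1) to $g_V$. The terms with $i\in V$ vanish. By Jensen's inequality, the term with $i\notin V$ is at most $\mathrm E\Phi(g_V)-\mathrm E\Phi(g_{V\cup\{i\}})$. Averaging over $V$ gives $\Delta_j\le C_*(d-j)(\Delta_j-\Delta_{j+1})$, and the claim follows.

(b) By continuity we may assume that $\nu$ has full support. Let $e_i=\nu_i/\pi_i$ be the ratio of the $i$th marginals, and define
$$G(t)=\log\mathrm E_\pi\prod_i\{1+t(e_i-1)\}^{1/\zeta},\qquad 0\le t\le1.$$
Then $G(0)=G'(0)=0$. Put $\psi_i=(e_i-1)/\{1+t(e_i-1)\}$. Under the corresponding reweighted measure, (2) gives
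$$G''(t)=\zeta^{-2}\mathrm{Var}\Big(\sum_i\psi_i\Big)-\zeta^{-1}\sum_i\mathrm E\psi_i^2\le0.$$
So $G(1)\le0$, and the variational formula for relative entropy yields $\sum_i\mathrm{KL}(\nu_i\|\pi_i)\le\zeta\,\mathrm{KL}(\nu\|\pi)$.

The same holds after conditioning on some coordinates, because conditioning is a limit of reweightings. Put $\Psi_j=\Delta_0-\Delta_j$, which is the average conditional relative entropy of $s_V$ given $s_{V^c}$. The chain rule gives $\Psi_j-\Psi_{j-1}\le(\zeta/j)\Psi_j$. Therefore
$$\Psi_j\ge\Delta_0\prod_{l=j+1}^d(1-\zeta/l)\ge(j/d)^{2\zeta}\Delta_0. \qquad∎$$

### C.2 Proof of Theorem 1

Each evaluation of $\nabla P$ takes at most $k$ queries, and each product with $A$ takes $O(\log n)$. Proposition 1 then gives the stated cost.

Let $Z=(B,s_{B^c},y_0)$. Algorithm 1 draws $Z$ given $s$, and then applies a kernel that is reversible for the conditional distribution given $Z$. So $\mathbf K$ is reversible with respect to $\pi$.

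Let $\mathbf G$ be the kernel that instead draws the block exactly from $\rho$. By Proposition 2,
$$\mathbf K=\tfrac12\mathbf G+\tfrac12\mathbf G', \tag{17}$$
where $\mathbf G'$ is a Markov kernel that preserves $\pi$.

We claim that $Z$ can be generated from a randomly erased copy of $s$. First, $y_0$ can be generated from $\tilde x\sim\mathcal N(x,I/(4L))$, by adding independent $\mathcal N(0,I-A^2/(4L))$ noise to $A\tilde x$.

Next, for $x_i\in[-1,1]$, the density of $\tilde x_i$ is at least the minimum of the two densities with means $\pm1$. This minimum does not depend on $x_i$, and its mass is
$$\vartheta=\Pr\{|\mathcal N(0,1)|>2\sqrt L\}.$$
Hence, independently for each $i\in B$, with probability $\vartheta$ we can draw $\tilde x_i$ without reading $x_i$. The unread coordinates form a uniform set of size $N\sim\mathrm{Binomial}(n,\vartheta)$, independent of $s$. The matrix $A$ depends only on $B$ and $s_{B^c}$. This proves the claim.

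By data processing, the divergence of $\nu\mathbf G$ from $\pi$ is at most $\mathrm E\Delta_N$. By (17) and convexity, that of $\nu\mathbf K$ is at most
$$(\Delta_0+\mathrm E\Delta_N)/2. \tag{18}$$
Lemma 1(a) gives $\mathrm E\Delta_N\le\exp\{-\vartheta n/(C_*d)\}\Delta_0$. So (18) is at most $\{1-\vartheta n/(4C_*d)\}\Delta_0$, as required. ∎

### C.3 Proof of Theorem 2

For bounded $d$, enumerate $\mathcal S$. Otherwise run Algorithm 1 with $\varrho=\sqrt d$, so that $n/d$ has order $d^{-2/k}$.

Under spectral independence, $N\ge\vartheta n/2\ge2\zeta$ with probability at least $1/2$. By Lemma 1(b) and (18), each step removes at least the fraction
$$\tfrac14\{\vartheta n/(2d)\}^{2\zeta}\ge d^{-a/2}/C$$
of the relative entropy. If $C_E\le\zeta$, Theorem 1 gives a rate at least as large, up to a constant.

Start at a maximizer $s^0$ of $\nabla f(0)^{\mathrm T}s$ over $\mathcal S$. Since $|f(s)-f(0)-\nabla f(0)^{\mathrm T}s|\le Ld/2$,
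$$\mathrm{KL}(\delta_{s^0}\|\pi)=-\log\pi(s^0)\le d(L+\log|\mathcal A|).$$
By Pinsker's inequality, $Cd^{a/2}\log(d/\varepsilon)$ steps give error $\varepsilon/2$. They use at most $Cd^a\log(1/\varepsilon)$ queries.

It remains to replace queries by gradients. Each derivative query concerns the map $t\mapsto\nabla f(z+tx)$ at $t=0$, where $z_B=0$ and $x$ is supported on $B$. Interpolate this map at $t=0,\delta,\dots,(k-2)\delta$. For small $\delta$ these points lie in the cube. By (7), the Taylor coefficients of order at most $k-2$ are recovered with error $O(\delta)$, uniformly in $f$ and for bounded $x$.

Run the exact and approximate algorithms with the same Gaussian draws, and discard an event of probability $\varepsilon/4$ on which some draw is large. All remaining errors tend to zero with $\delta$, uniformly over the class. Indeed, the calculations are polynomial in bounded quantities, apart from the exactly known vector $b$. That vector only shifts the fields in (8), and it cancels in (9). The proposal and acceptance probabilities are Lipschitz in the fields and in the log ratio. So a sufficiently small $\delta$ changes the output law by at most $\varepsilon/2$. ∎

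### C.4 Proof of Corollary 1

Consider an order-$p$ tensor whose entries are independent standard Gaussians or zero. The usual net argument bounds its norm by $C_p\sqrt d$ with probability at least $1-e^{-d}$. So the nonlinear part of $f$ is at most $Cd$ on $|x|\le\sqrt d$. By (10) with $n=d$, the potential is mean-field. Apply Theorem 2 with the quoted bound on $C_E$. ∎

## D Proof of Proposition 3

Notation in this section is local. Let $\mathrm E_i$ be conditional expectation given $s_{-i}$, and put
$$D_i=I-\mathrm E_i,\qquad m_i=\mathrm E_is_i,\qquad v_i=1-m_i^2,\qquad u_i=v_i\,\partial_ig .$$
Then $D_ig=(s_i-m_i)\partial_ig$ and $u_i=\mathrm E_i(s_iD_ig)$. In $L^2(\pi)$, $\|D_ig\|^2=\mathrm E\,v_i(\partial_ig)^2$.

### D.1 Two spins

**Lemma 2.** *Let $\pi(s_1,s_2)\propto\exp(Js_1s_2+h_1s_1+h_2s_2)$ with $|J|\le1/2$. For every $g$,*
$$2\langle D_1g,D_2g\rangle\ge-2J\,\mathrm E(u_1u_2)-(J^2+J^4)(\|D_1g\|^2+\|D_2g\|^2).$$

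*Proof.* The case $J=0$ follows from (19) below. Otherwise, by changing the sign of $s_2$, assume $J>0$.

Let $r$ be the correlation of the two spins, and put $\tau_i^2=\mathrm Ev_i=(1-r^2)\mathrm{Var}(s_i)$. Each $m_i$ is an affine function of the other spin, with slope at most $J$. The product of the two slopes is $r^2$, so $0\le r\le J$.

Write $g$ as a constant plus $as_1/\tau_1+bs_2/\tau_2+g^\perp$, where $g^\perp$ is orthogonal to $1,s_1,s_2$. Put $e=\|g^\perp\|$. Since $\mathrm E_ig^\perp=0$, direct calculation gives
$$\|D_1g\|^2=a^2+e^2,\qquad\|D_2g\|^2=b^2+e^2,\qquad\langle D_1g,D_2g\rangle=e^2-rab. \tag{19}$$
Moreover $u_1=av_1/\tau_1+\mathrm E_1(s_1g^\perp)$, so $\mathrm Eu_1=a\tau_1$. Likewise $\mathrm Eu_2=b\tau_2$.

*The covariance of $u_1$ and $u_2$.* The variable $v_1$ takes the values $z_\pm^2$, where $z_\pm=\mathrm{sech}(h_1\pm J)$, with some probabilities $q$ and $1-q$. We have $|z_+-z_-|\le J$. By Cauchy–Schwarz, $\mathrm Ev_1\ge q(1-q)(z_++z_-)^2$. Hence $\mathrm{Var}(v_1)\le J^2\tau_1^2$.

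It follows that $u_1$ has standard deviation at most $J|a|+e$, and $u_2$ at most $J|b|+e$. Each is a function of one spin, so $|\mathrm{Cov}(u_1,u_2)|$ is $r$ times the product of their standard deviations. Using $J^2(J|a|+e)^2\le(1+J^2)(J^4a^2+e^2)$, we obtain
$$2J|\mathrm{Cov}(u_1,u_2)|\le(J^4+J^6)(a^2+b^2)+2(1+J^2)e^2. \tag{20}$$

*The main term.* We show that
$$|r-J\tau_1\tau_2|\le\tfrac{15}{16}J^2. \tag{21}$$
Put $X=\pi_{++}\pi_{--}$, $Y=\pi_{+-}\pi_{-+}=e^{-4J}X$ and $t=\pi_{++}+\pi_{--}$. The covariance of the spins is $\sigma=4(X-Y)$. Their covariance matrix has determinant $16\{X(1-t)+Yt\}$. The ratio of these two quantities is $\Gamma=r/(\tau_1\tau_2)$, and $r^2\le\Gamma\sigma$.

With $\beta_\pm=\pm(e^{\pm4J}-1)/4$, we have
$$\frac1\Gamma-\frac1{\beta_+}=4(1-t),\qquad\frac1{\beta_-}-\frac1\Gamma=4t,\qquad\sigma=16\beta_+Y=16\beta_-X.$$
Since $Y\le(1-t)^2/4$ and $X\le t^2/4$, either choice $\beta=\beta_\pm$ satisfies $\sigma\le(\beta/4)(1/\Gamma-1/\beta)^2$. Therefore
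$$r\le\sinh x,\qquad x=\tfrac12|\log(\beta/\Gamma)|.$$

Choose $\beta=\beta_+$ if $\Gamma\ge J$, and $\beta=\beta_-$ otherwise. Then $\Gamma$ lies between $J$ and $\beta$. Put $y=\frac12|\log(\Gamma/J)|$. With the corresponding choice of sign,
$$x+y=J\pm\tfrac12\log\frac{\sinh2J}{2J},\qquad0\le\tfrac12\log\frac{\sinh2J}{2J}\le\frac{J^2}3,$$
and
$$|r-J\tau_1\tau_2|=r\,|1-J/\Gamma|\le2e^{\mp y}\sinh x\,\sinh y\le e^{\mp y}\{\cosh(x+y)-1\}.$$
In the first case, this is at most $\cosh(7J/6)-1\le0.71J^2$. In the second, it is at most $e^{1/2}(\cosh J-1)\le0.85J^2$. This proves (21).

Combining (19)–(21) gives
$$2\langle D_1g,D_2g\rangle+2J\,\mathrm E(u_1u_2)\ge-\big(\tfrac{15}{16}J^2+J^4+J^6\big)(a^2+b^2)-2J^2e^2.$$
Since $J^6\le J^2/16$, the lemma follows. ∎

### D.2 Summing over pairs

Fix $s$, and put $\alpha=-\lambda_{\min}(H(s))$. The trace of $H(s)$ is zero, so $0\le\alpha\le w$ and $\lambda_{\max}(H(s))\le w-\alpha$. The diagonal entries of $(H+\alpha I)(\lambda_{\max}I-H)\succeq0$ give
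$$\sum_jH_{ij}^2\le\alpha(1-\alpha)\le\tfrac14.$$
Hence $|H_{ij}|\le1/2$, and
$$\sum_j(H_{ij}^2+H_{ij}^4)\le\alpha(1-\alpha)(1+\alpha)\le\alpha .$$

Given all spins except $i$ and $j$, the pair has interaction $H_{ij}(s)$, which does not depend on $s_i$ or $s_j$. Apply Lemma 2 conditionally, and sum over pairs. Using $u^{\mathrm T}Hu\le(w-\alpha)\sum_iv_i(\partial_ig)^2$, we get
$$\sum_{i\ne j}\langle D_ig,D_jg\rangle\ge-\mathrm E\Big\{u^{\mathrm T}Hu+\alpha\sum_iv_i(\partial_ig)^2\Big\}\ge-w\sum_i\|D_ig\|^2.$$
So the operator $\mathcal D=\sum_iD_i$ satisfies $\|\mathcal Dg\|^2\ge(1-w)\langle g,\mathcal Dg\rangle$. It is positive semidefinite, and its kernel consists of the constants.Its nonzero eigenvalues are therefore at least $1-w$, which is the claim. ∎

## E Proofs of Theorem 3 and Proposition 4

### E.1 Theorem 3(i)

On binary variables, a single-site reweighting adds an affine function to $f$ and leaves $H$ unchanged. By Proposition 3, $\pi$ is $1/(1-w)$-spectrally independent. Apply Theorem 2. ∎

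### E.2 Theorem 3(ii)

Fix $1<w'<w$. Let $I(t)=t^2/2+O(t^4)$ be the large deviation rate function for an average of uniform signs. Choose $t_0\in(0,1)$, and then $\eta\in(0,t_0/2)$, such that
$$w'(t_0-2\eta)^2/2>I(t_0).$$
Take a smooth function $G$ that vanishes on $(-\infty,\eta]$, with $0\le G''\le w'$ and $G''=w'$ on $[2\eta,\infty)$. For $v\in\{-1,1\}^d$, put
$$f_v(x)=d\,G(v^{\mathrm T}x/d).$$
Then $\|\nabla^jf_v\|\le d^{1-j/2}\sup|G^{(j)}|$, so $f_v$ is mean-field. For $i\ne j$,
$$H_{ij}(s)=v_iv_j\{G''(v^{\mathrm T}s/d)+O(1/d)\}/d.$$
The spectral width is thus at most $w'+O(1/d)\le w$ for large $d$.

Under the uniform distribution, $\mathrm Ee^{f_v}\ge\exp\{d[G(t_0)-I(t_0)]-o(d)\}\to\infty$. Since $f_v=0$ where $v^{\mathrm T}s\le\eta d$, the target gives the set $\{v^{\mathrm T}s>\eta d\}$ probability tending to one.

Fix the internal randomness of an algorithm that makes at most $N$ queries, and answer every query with zero. This determines at most $N+1$ points of the cube, including the output. Let $v$ be uniform. By Hoeffding's inequality, the probability that one of these points has $v^{\mathrm T}x>\eta d/2$ is at most $(N+1)e^{-\eta^2d/8}$. Outside this event, the zero answers are correct for $f_v$, and the output misses $\{v^{\mathrm T}s>\eta d\}$.

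Averaging over the internal randomness shows that, for large $d$, the error exceeds $1/2$ for some $v$ unless $N+1\ge e^{\eta^2d/8}/4$. ∎

### E.3 Proposition 4

Use the extension $f(x)=\sum_iv_i(3x_i-x_i^3)/2$. Its Hessian norm is at most $3$ on the cube. On $\mathcal S$ it equals $v^{\mathrm T}s$ and has zero gradient. Each query at a state therefore has at most $d+1$ possible answers.

With its randomness fixed, an algorithm making $N$ queries has at most $(d+1)^N$ possible outputs. For uniform $v$, its output satisfies $v^{\mathrm T}s\ge d/2$ with probability at most $(d+1)^Ne^{-d/8}$. Under $\pi_v$ this event has probability tending to one, because $\tanh1>1/2$. Hence $N=\Omega(d/\log d)$. ∎
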